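# Beyond $\sqrt n$: Guided Algorithms for Maximizing, Sketching and Learning Submodular Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For submodular maximization under an arbitrary constraint, the known general method replaces the objective by an explicit function and loses a factor of about $\sqrt n$. The same factor is the best known for sketching a monotone submodular function and for learning one from examples, while the lower bounds of Balcan and Harvey (2011) stand at about $n^{1/3}$. We show that $1/3$ is the correct exponent for all three problems. For a nonnegative, not necessarily monotone submodular function and any down-closed constraint, we obtain ratio $\Omega(n^{-1/3})$ with $3n+1$ non-adaptive queries. A deterministic version has the same asymptotic ratio with polynomially many queries, and no algorithm with polynomially many queries does better by more than a factor $O(\log^{1/3}n)$. Further, monotone submodular functions have polynomial-size $O(n^{1/3})$-sketches and are PMAC-learnable within $O(n^{1/3})$ in polynomial time. Finally, every normalized monotone submodular function is within $O(n^{1/3}\log n)$ of a coverage function.

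## 1 Introduction

A function $f:2^{\mathcal U}\to\mathbb R_{\ge0}$ on a ground set of size $n$ is *submodular* if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$. It is *monotone* if $f(A)\le f(B)$ whenever $A\subseteq B$. The problem SM asks for a set of maximum value in a family $\mathcal I$ of feasible sets. The cost of an algorithm is the number of values of $f$ that it queries.

Chen, Nath, Peng and Kuhnle [8] studied SM for size and matroid constraints. They showed that a combinatorial algorithm can pass ratio $1/e$ under a size constraint if it is guided by a set of low value. For those two constraints, the best possible ratio is now known to lie between $2\sqrt3-3\approx0.464$ [1] and $0.471$ [2, 12].

Much less is known when $\mathcal I$ has no exchange structure. For monotone $f$, one can build the explicit approximation of Goemans, Harvey, Iwata and Mirrokni [13] and optimize it over $\mathcal I$, at a loss of $O(\sqrt n\log n)$. That approximation also underlies the best known bounds for three basic questions:

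- How well can $f$ be described in polynomial space [3]?
- How well can it be learned from random examples [5]?
- How well can it be approximated by a coverage function [9]?

For each question, the known lower bound is $\tilde\Omega(n^{1/3})$ and comes from the matroids of Balcan and Harvey [5], who left the gap open. This leads to the following question.

> *Is a loss of $\sqrt n$ necessary to maximize a submodular function under an arbitrary constraint, to sketch it, or to learn it?*

| Problem | Previous factor | This paper | Lower bound |
|---|---|---|---|
| SM, arbitrary down-closed $\mathcal I$ | $O(\sqrt n\log n)$, monotone [13] | $O(n^{1/3})$, also non-monotone | $\Omega((n/\log n)^{1/3})$, Theorem 2.2 |
| Polynomial-size sketch | $\tilde O(\sqrt n)$ [13, 3] | $O(n^{1/3})$ | $\tilde\Omega(n^{1/3})$ [5] |
| PMAC learning | $O(\sqrt n)$ [5] | $O(n^{1/3})$ | $\tilde\Omega(n^{1/3})$ [5] |
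| Approximation by coverage | $O(\sqrt n\log n)$ [9] | $O(n^{1/3}\log n)$ | $\tilde\Omega(n^{1/3})$ [9] |

*Table 1: Approximation factors. The last three rows concern monotone functions.*

### 1.1 Contributions

First, we determine the query approximability of SM over arbitrary down-closed constraints, up to a factor $O(\log^{1/3}n)$. Our randomized algorithm uses a linear number of queries in a single round (Theorem 2.1). It runs in polynomial time whenever explicit coverage functions can be approximately maximized over $\mathcal I$. We also give a deterministic version (Theorem 2.9).

Second, we close the gaps for sketching and learning, up to logarithmic factors (Theorem 3.1). The learner works for every distribution, makes no queries, and runs in polynomial time. Finally, we do the same for approximation by coverage functions (Theorem 3.2).

All of these results use one idea. Take a well-spread distribution over sets of value at most $\tau$, and let the *guidance set* $T$ be the union of at most $t$ samples. Conditioning on $T$ costs at most $t\tau$. The marginal gains with respect to $T$ then certify that a set of value at most $\tau$ adds only $O(\tau\sqrt{n/t})$ to $T$. The two terms balance at $t=n^{1/3}$.

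### 1.2 Additional Related Work

**Approximation everywhere.** Goemans et al. [13] also proved that polynomially many queries cannot approximate $f$ on all sets within $o(\sqrt n/\log n)$. Our results are consistent with this. Our sketches are not built from polynomially many queries, and our maximization algorithms do not approximate $f$ everywhere.

**Larger classes.** For fractionally subadditive functions, the exponent $1/2$ is tight for sketching and learning [3, 4]. Our bounds therefore separate submodular functions from that class by a polynomial factor.

**Relationship to Chen et al. [8].** We borrow the term *guidance set* from [8]. There, the set is a local optimum that a greedy algorithm avoids. Here, it is a random union whose marginal gains serve as weights.

**Borrowed tools.** Lemma 2.3 computes an approximately proportionally fair point [14]. Lemma 2.6 uses the greedy vector of Edmonds [10]. Two disjoint sets handle non-monotonicity, as in InterlaceGreedy [15]. We also use a halving argument [16] and Occam's razor [6]. The hard instances in Theorem 2.2 adapt the construction of [5]. The main new ingredient is the combination of Lemmas 2.5–2.7.

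### 1.3 Preliminaries

**Notation.** Throughout, $t=\lceil n^{1/3}\rceil$. We write $\Delta(B|T)=f(B\cup T)-f(T)$ and $f^{\max}(A)=\max_{S\subseteq A}f(S)$. For a vector $y$, let $y(B)=\sum_{x\in B}y_x$. A maximum over the empty set is $0$. For a set $T$, define
$$w^T_x=\max\{\Delta(x|T),0\},$$
so that $w^T_x=0$ for $x\in T$.

**Submodularity.** A nonnegative submodular function is subadditive. Hence, if $A_1,\dots,A_t$ all satisfy $f^{\max}(A_i)\le\tau$, every subset of their union has value at most $t\tau$. Also, for disjoint $T^1,T^2$,
$$f(B)\le f(B\cup T^1)+f(B\cup T^2).\tag{1}$$
We use two published results on nonnegative submodular functions.

- A uniformly random subset of $A$ has expected value at least $f^{\max}(A)/4$ [11].
- Deterministic double greedy finds a subset of $A$ of value at least $f^{\max}(A)/3$ with $O(n)$ queries [7].

**Constraints.** The family $\mathcal I$ is nonempty, closed under taking subsets, and known to the algorithm. We denote an optimal solution by $O$ and its value by OPT. For monotone $f$, closure under subsets is no restriction: optimize over the downward closure and return a feasible superset.

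**Coverage functions.** A *coverage function* is a nonnegative combination of functions $B\mapsto\mathbf 1[B\cap C\ne\emptyset]$. For $v\ge0$, the function $B\mapsto\max_{x\in B\cap P}v_x$ is a coverage function, by summing over the level sets of $v$. A *layered function* is a sum of such terms over disjoint sets $P$. Nonnegative linear functions are layered.

**Sketching and learning.** A *$\rho$-sketch* of $f$ describes a function $h$ with $h(B)\le f(B)\le\rho h(B)$ for all $B$. A *PMAC learner with factor $\rho$* [5] receives independent samples $(B,f(B))$ from an unknown distribution. With probability at least $1-\delta$, it must output an $h$ that satisfies the same inequalities on a fresh sample with probability at least $1-\varepsilon$.

**Organization.** Section 2 treats maximization, and Section 3 treats sketching and learning. Section 4 discusses limitations. The appendices contain the remaining proofs.

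## 2 A Randomized $\Omega(n^{-1/3})$-approximation in $O(n)$ Queries

For a distribution $\mu$ on subsets of $\mathcal U$ and a vector $w\ge0$, define
$$p_x=\Pr_{A\sim\mu}[x\in A],\qquad L(B)=\sum_{x\in B}\frac1{p_x},\qquad c_w(B)=\mathbb E_{A\sim\mu}\Big[\max_{x\in A\cap B}w_x\Big],$$
with $1/0=\infty$. We say that $\mu$ is *spread* for a family $\mathcal F$ if it is supported on $\mathcal F$ and $L(B)\le2n$ for every $B\in\mathcal F$.

> **Algorithm 1.**
>
> 1. Compute a distribution $\mu$ that is spread for $\mathcal I$ and has at most $n+1$ sets in its support.
> 2. For each support set $A$, draw a uniformly random $R_A\subseteq A$. Give it the score $f(R_A)$.
> 3. Set $T^1=T^2=\emptyset$. For $i=1,\dots,t$:
>    - draw $A_i\sim\mu$ and an independent uniform side $\sigma_i\in\{1,2\}$;
>    - form the layer $P_i=A_i\setminus(T^1\cup T^2)$;
>    - set $v_x=w_x^{T^{\sigma_i}}$ for all $x\in P_i$, and then add $P_i$ to $T^{\sigma_i}$.
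> 4. Find $S\in\mathcal I$ maximizing $G(S)=\sum_{i=1}^t\max_{x\in S\cap P_i}v_x$.
> 5. For each positive term of $G(S)$, put one maximizing element into $X^{\sigma_i}$. Give $X^1$ and $X^2$ the scores $v(X^1)$ and $v(X^2)$.
> 6. Return a set of highest score.

**Algorithm overview.** If some support set has a valuable subset, Step 2 finds a good solution. Otherwise, the guidance sets $T^1,T^2$ have small value, so $O$ keeps a large gain with respect to one of them. We show that each new layer then contributes substantially to $G(O)$. Since $G$ is explicit, maximizing it takes no further queries.

**Theorem 2.1.** *Let $(f,\mathcal I)$ be an instance of SM. Algorithm 1 makes at most $3n+1$ queries, all chosen before any answer is seen. It returns a feasible set of expected value at least $\mathrm{OPT}/(24t)$.*

*Given a subroutine with ratio $\alpha$ for maximizing layered functions over $\mathcal I$, the algorithm can be implemented with $O(n^2)$ calls and polynomial additional time. Its ratio is then at least $\alpha^2/(24t)$.*

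The next theorem, proved in Appendix B, shows that the exponent is optimal even with $2^{n^{o(1)}}$ adaptive queries.

**Theorem 2.2.** *For all $n\ge2$ and $Q\ge1$, there is a down-closed family $\mathcal I$ on which every randomized algorithm with at most $Q$ queries has ratio $O\big((\log(nQ)/n)^{1/3}\big)$, even for monotone objectives.*

### 2.1 Spread Distributions and Witnesses

The following lemma is proved in Appendix A.

**Lemma 2.3.** *For every nonempty family $\mathcal F$, there is a list of at most $8n^2$ members whose uniform distribution is spread for $\mathcal F$. It can be found with $O(n^2)$ maximizations of nonnegative linear functions over $\mathcal F$. If these are only $\alpha$-approximate, the list satisfies $L(B)\le2n/\alpha$ for all $B\in\mathcal F$.*

By Carathéodory's theorem, the support can be reduced to $n+1$ sets in polynomial time without changing $p$. This implements Step 1.

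**Definition 2.4.** A vector $y$ is a *$(w,\tau)$-witness* for $\mu$ if $0\le y\le w$ and $y(A)\le\tau$ for every $A$ in the support of $\mu$.

**Lemma 2.5.** *If $y$ is a $(w,\tau)$-witness and $L(B)<\infty$, then*
$$y(B)^2\le\tau\,L(B)\,c_w(B).$$

*Proof.* We have
$$\sum_{x\in B}p_xy_x^2=\mathbb E\sum_{x\in A\cap B}y_x^2\le\mathbb E\Big[y(A)\max_{x\in A\cap B}w_x\Big]\le\tau c_w(B).$$
By Cauchy–Schwarz, $y(B)^2\le L(B)\sum_{x\in B}p_xy_x^2$. ∎

### 2.2 Guiding with Random Unions

The first lemma below bounds $f$ from above in terms of marginal gains. The second bounds it from below in terms of the same gains.

**Lemma 2.6.** *Suppose that $f^{\max}(A)\le\tau$ on the support of $\mu$. For all sets $B$ and $T$, there is a $(w^T,\tau)$-witness $y$ with $y(B)\ge\Delta(B|T)$.*

*Proof.* Write $B\setminus T=\{x_1,\dots,x_m\}$. Set
$$y_{x_j}=\max\{0,\ \Delta(x_j\mid T\cup\{x_1,\dots,x_{j-1}\})\},$$
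and let $y$ be zero elsewhere. Telescoping gives $y(B)\ge\Delta(B|T)$, and submodularity gives $y\le w^T$.

For a support set $A$, let $P=\{x\in A:y_x>0\}$. Each $x_j\in P$ satisfies $y_{x_j}\le\Delta(x_j\mid P\cap\{x_1,\dots,x_{j-1}\})$. Hence $y(A)\le f(P)-f(\emptyset)\le\tau$. ∎

**Lemma 2.7.** *Let $T_0\subseteq T_1\subseteq\dots\subseteq T_r$, and consider the sum*
$$\sum_{i=1}^r\ \max_{x\in B\cap(T_i\setminus T_{i-1})}w_x^{T_{i-1}}.$$
*Let $X\subseteq B$ consist of one maximizer from each positive term. Then $f(X)$ is at least this sum.*

*Proof.* Add the elements of $X$ in order of $i$. The elements that precede the maximizer $x$ of term $i$ all lie in $T_{i-1}$. So $x$ gains at least $\Delta(x|T_{i-1})$. Sum these gains and use $f(\emptyset)\ge0$. ∎

Applying Lemma 2.7 to each side of Algorithm 1 gives
$$f(X^\sigma)\ge v(X^\sigma)\quad(\sigma=1,2),\qquad v(X^1)+v(X^2)=G(S).\tag{2}$$

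Now fix the state $(T^1,T^2)$ before an iteration of Step 3, and let $Z=T^1\cup T^2$. The expected contribution of the next layer to $G(B)$ is
$$\gamma(B)=\frac{c_1+c_2}2,\qquad\text{where }c_\sigma=c_{w^{T^\sigma}}(B\setminus Z).$$

**Lemma 2.8.** *Let $\tau>0$, and suppose that $f^{\max}(A)\le\tau$ on the support of $\mu$. In every state, each $B\in\mathcal I$ with $f(B)\ge6t\tau$ satisfies $\gamma(B)\ge f(B)/(6t^2)$.*

*Proof.* Let $B'=B\setminus Z$. Each of $B\cap Z$, $T^1$ and $T^2$ lies in a union of $t$ support sets, so each has value at most $t\tau$. By subadditivity, (1), and Lemmas 2.5 and 2.6,
$$\begin{aligned}
f(B)&\le f(B\cap Z)+f(B'\cup T^1)+f(B'\cup T^2)\\
&\le3t\tau+\Delta(B'|T^1)+\Delta(B'|T^2)\\
&\le3t\tau+\sqrt{2n\tau}\,(\sqrt{c_1}+\sqrt{c_2})\\
&\le \frac{f(B)}2+\sqrt{8n\tau\,\gamma(B)}.
\end{aligned}$$
Since $n\le t^3$, it follows that
$$\gamma(B)\ge\frac{f(B)^2}{32n\tau}\ge\frac{6t\,f(B)}{32n}\ge\frac{f(B)}{6t^2}.\qquad∎$$

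*Proof of Theorem 2.1.* Step 2 makes at most $n+1$ queries. The layers are disjoint, so Step 3 makes at most $n+t\le2n$ queries. The queried sets depend only on $\mu$ and the random choices. Every candidate is a subset of a feasible set, and by (2) its value is at least its score.

Assume $\mathrm{OPT}>0$, and set $\tau=\mathrm{OPT}/(6t)$. If some support set has $f^{\max}(A)>\tau$, then $\mathbb E f(R_A)\ge\mathrm{OPT}/(24t)$. Otherwise, Lemma 2.8 applies to $O$ in each of the $t$ iterations, so
$$\mathbb E\,G(S)\ge\mathbb E\,G(O)\ge\frac{\mathrm{OPT}}{6t}.$$
By (2), the highest score is then at least $\mathrm{OPT}/(12t)$ in expectation.

With an $\alpha$-approximate subroutine, Lemma 2.3 gives $L\le2n/\alpha$ on $\mathcal I$. This multiplies the bound of Lemma 2.8 by $\alpha$. Step 4 loses one more factor of $\alpha$. ∎

### 2.3 A Deterministic Approximation Algorithm

Lemma 2.8 holds in every state. A set $B$ with small $\gamma(B)$ can therefore be ruled out without querying it, which allows a halving argument.

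**Theorem 2.9.** *There is a deterministic algorithm for SM with ratio $1/(48t)$ that makes $O(n^{7/3}\log n)$ queries.*

*Proof.* Compute $\mu$ as before, and run double greedy on every support set. Let $m$ be the largest value of a feasible set with at most one element. Then $m\le\mathrm{OPT}\le nm$, and we may assume $m>0$.

For each $V=2^jm$ in $[m,nm]$, set $\mathcal C=\mathcal I$ and run the following variant of Step 3. Before each iteration, compute $w^{T^1}$ and $w^{T^2}$ with $O(n)$ queries. Call $B\in\mathcal C$ *weak* if $\gamma(B)<V/(6t^2)$.

- If at least half of $\mathcal C$ is weak, delete the weak sets and restart Step 3. If $\mathcal C$ becomes empty, abandon this $V$.
- Otherwise, choose the support set $A_i$ and side $\sigma_i$ that maximize the average over $B\in\mathcal C$ of the new term of $G(B)$. This average is at least the average of $\gamma$, which is at least $V/(12t^2)$.

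If all $t$ iterations finish, some feasible set has $G(B)\ge V/(12t)$. Steps 4 and 5 then give a set of value at least $V/(24t)$. The algorithm returns the best set found.

Each restart at least halves $\mathcal C$, so there are at most $n+1$ restarts for each $V$. This gives the query bound.

For the ratio, consider the $V$ with $V\le\mathrm{OPT}<2V$, and let $\tau=V/(6t)$. If a support set has $f^{\max}(A)>\tau$, double greedy finds value at least $V/(18t)$. Otherwise $O$ is never weak, by Lemma 2.8. Then $\mathcal C$ stays nonempty, so some run finishes. In both cases the value is at least $\mathrm{OPT}/(48t)$. ∎

## 3 Sketching and Learning within $O(n^{1/3})$

In this section, $f$ is nonnegative, monotone and submodular.

**Theorem 3.1.**

*(a) The function $f$ has an $8t$-sketch that consists of $O(n^4\log n)$ bits and $O(n\log n)$ values of $f$ rounded to powers of two. The sketch can be evaluated in polynomial time.*

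*(b) Such functions are PMAC-learnable with factor $8t$, in polynomial time, from $O\big((n^4\log n+\log(1/\delta))/\varepsilon\big)$ samples.*

**Theorem 3.2.** *If $f(\emptyset)=0$, there is a coverage function $g$ with $g\le f\le O(n^{1/3}\log n)\,g$.*

Theorem 3.2 is proved in Appendix C.

**Overview of analysis.** We average the vectors $w^T$ over random guidance sets and obtain one vector that works for all sets $B$. A learner cannot compute this vector, because it cannot query marginal gains. However, the properties we need are linear constraints, so it can find a substitute by linear programming.

**Lemma 3.3.** *Suppose that $f(A)\le\tau$ on the support of $\mu$. Let $a=\mathbb E_{A\sim\mu}f(A)$, and let $r\ge1$ be an integer. There is a vector $w$ with $0\le w_x\le f(\{x\})$ such that, for every set $B$:*

1. *$c_w(B)\le f(B)/r$;*
2. *some $(w,\tau)$-witness $y$ has $y(B)\ge f(B)-ra$.*

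*Proof.* Draw $A_1,\dots,A_r$ independently from $\mu$. Let $T_i=A_1\cup\dots\cup A_i$, with $T_0=\emptyset$, and define
$$w=\frac1r\sum_{i=1}^r\mathbb E\,w^{T_{i-1}}.$$
Submodularity gives $w_x\le f(\{x\})$.

The quantity $c_w(B)$ is convex in $w$, and $A_i$ is independent of $T_{i-1}$. Therefore
$$r\,c_w(B)\le\mathbb E\sum_{i=1}^r\max_{x\in B\cap A_i}w_x^{T_{i-1}}\le f(B).$$
The last step uses Lemma 2.7, monotonicity, and the fact that $w^{T_{i-1}}$ vanishes on $T_{i-1}$.

For the second claim, take the witness of Lemma 2.6 for each pair $(B,T_{i-1})$, and average these in the same way. The result is a $(w,\tau)$-witness. Its sum over $B$ is at least $f(B)-ra$, because
$$\mathbb E\,\Delta(B|T_{i-1})\ge f(B)-\mathbb E f(T_r)\ge f(B)-ra.\qquad∎$$

A *test* consists of a list of at most $8n^2$ sets and a vector $u\in\{0,\dots,t\}^{\mathcal U}$. With $\mu$ uniform on the list, a set $B$ *passes* the test if
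$$L(B)\le2n\qquad\text{and}\qquad c_u(B)\le2.$$
A test takes $O(n^3)$ bits and can be evaluated in polynomial time.

**Lemma 3.4.** *Let $\mathcal S$ be a family of sets with known values, and let $\tau>0$. Call $B\in\mathcal S$ low if $f(B)\le\tau$, and high if $f(B)\ge4t\tau$. Suppose that some set is low. In time polynomial in $n$ and $|\mathcal S|$, and without queries, one can find a test that every low set passes and every high set fails.*

*Proof.* Apply Lemma 2.3 to the low sets. Let $\mu$ be uniform on the resulting list, and let $W$ be the union of the list. Find $w\ge0$, and a vector $y^B$ for each high set $B$, such that:

- $w_x\le\tau$ for all $x\in W$;
- $c_w(B)\le\tau/t$ for every low $B$;
- $y^B$ is a $(w,\tau)$-witness and $y^B(B)\ge3t\tau$, for every high $B$.

With one auxiliary variable for each maximum in $c_w$, this is a linear program of polynomial size. After scaling the variables by $\tau$, its coefficients have $O(\log n)$ bits. It is feasible by Lemma 3.3 with $r=t$.

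Set $u_x=\lceil tw_x/\tau\rceil$ on $W$, and $u_x=0$ elsewhere. Only coordinates in $W$ affect $c_w$, so for every $B$,
$$\frac t\tau c_w(B)\le c_u(B)\le\frac t\tau c_w(B)+1.$$
Hence every low set passes. If a high set $B$ passed, then $c_w(B)\le2\tau/t$, and Lemma 2.5 would give
$$y^B(B)^2\le\tau\cdot2n\cdot\frac{2\tau}t\le4t^2\tau^2.$$
This contradicts $y^B(B)\ge3t\tau$. ∎

*Proof of Theorem 3.1.* For $f(B)>0$, call $2^{\lceil\log_2f(B)\rceil}$ the *scale* of $B$. If $B\neq\emptyset$ and $x$ is its most valuable element, then $f(\{x\})\le f(B)\le nf(\{x\})$. Thus $f$ has only $O(n\log n)$ distinct scales.

Given a family $\mathcal S$ with known values, build the test of Lemma 3.4 for each scale $\tau$ that occurs in $\mathcal S$. Let $Z$ be the union of the members of $\mathcal S$ of value zero. Define $h$ as follows.

- If $\mathcal S$ has a member of value zero and $B\subseteq Z$, let $h(B)=0$.
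- Otherwise, let $h(B)=\tau^*/2$, where $\tau^*$ is the least scale whose test $B$ passes. If there is no such scale, let $h(B)=0$.

We claim that
$$h(B)\le f(B)\le8t\,h(B)\qquad\text{for all }B\in\mathcal S.\tag{3}$$
If $f(B)=0$, the first rule applies. If $f(B)>0$, it does not, by subadditivity and monotonicity. In that case $B$ passes the test of its own scale, so $\tau^*<2f(B)$. It also passes the test of $\tau^*$, so $f(B)<4t\tau^*$. This proves (3).

Taking $\mathcal S=2^{\mathcal U}$ proves (a).

For (b), let $\mathcal S$ consist of the $m$ samples. The scales of $f$ are fixed before sampling. Hence $h$ belongs to a fixed class of $2^{O(n^4\log n)}$ functions. A function that violates the inequalities in (3) with probability more than $\varepsilon$ satisfies them on all samples with probability at most $e^{-\varepsilon m}$. A union bound over the class completes the proof. ∎

## 4 Discussion and Limitations

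The optimal loss is $n^{1/3}$, up to logarithmic factors, for maximization under arbitrary down-closed constraints, for sketching, for learning, and for approximation by coverage functions. The exact logarithmic factors remain open.

Theorems 2.1 and 2.9 bound queries. Polynomial running time for Algorithm 1 requires a subroutine for the constraint, and the deterministic algorithm may take exponential time between queries. These results do not improve the constants known for size or matroid constraints. We have not optimized the sketch size or the sample complexity, and we make no claim about practical performance.

## A Finding a Spread Distribution: Proof of Lemma 2.3

Let $W$ be the union of $\mathcal F$. Start with a list of $n$ members that cover $W$, allowing repetitions. Such a list is obtained by maximizing, exactly or approximately, the indicator function of each element.

Let $N$ be the current length of the list, and let $d_x$ be the number of listed sets that contain $x$. For the uniform distribution on the list,
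$$L(B)=N\sum_{x\in B}\frac1{d_x}\qquad(B\in\mathcal F).$$
Maximize this linear function over $\mathcal F$. If the answer $B$ has $L(B)>2n$, append it and repeat. Otherwise stop. At that point all members have $L\le2n$, or $L\le2n/\alpha$ in the approximate case.

To bound $N$, let $H_j$ be the $j$th harmonic number, with $H_0=0$. The potential $\sum_{x\in W}H_{d_x-1}$ lies in $[0,nH_{N-1}]$. Appending $B$ at length $N$ raises it by $\sum_{x\in B}1/d_x>2n/N$. So whenever the list has length $N$,
$$2n(H_{N-1}-H_{n-1})\le nH_{N-1}.$$
Thus $\ln N\le H_{N-1}\le2H_{n-1}\le2+2\ln n$, which gives $N\le e^2n^2<8n^2$. ∎

## B The Query Lower Bound: Proof of Theorem 2.2

As in [5], we plant low-valued sets along a lossless expander. Let
$$M=(Q+1)n,\qquad b=\lceil\log_2M\rceil+2,\qquad r=\Big\lfloor\Big(\frac n{33b}\Big)^{1/3}\Big\rfloor,\qquad s=rb.$$
If $r<2$, the theorem is trivial. Assume $r\ge2$, and note that $sr\le n$.

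**The constraint.** We first find sets $A_1,\dots,A_M$ of size $s$ whose unions $A(J)=\bigcup_{j\in J}A_j$ satisfy
$$|A(J)|\ge|J|(s-b)\qquad\text{whenever }|J|\le2r+1.\tag{4}$$
Take $s$ disjoint parts of $\mathcal U$, each of size $\lfloor n/s\rfloor\ge n/(2s)$. Each set picks one element from each part, uniformly and independently.

Fix $J$ of size $j$ with $1\le j\le2r+1\le3r$, and reveal its $js$ picks in order. Each pick repeats an earlier one with conditional probability at most $2js/n$. The probability of at least $bj$ repeats is therefore at most
$$\binom{js}{bj}\Big(\frac{2js}n\Big)^{bj}\le\Big(\frac{6e\,r^3b}n\Big)^{bj}\le2^{-bj}.$$
Since $\sum_{j\ge1}M^j2^{-bj}<1$, some choice satisfies (4). Let $\mathcal I$ consist of all subsets of the sets $A_j$.

**The objectives.** Put $\Psi(S,J)=|S\cup A(J)|-|J|(s-2b)$. For $D\subseteq[M]$, define
$$f_D(S)=\min\Big\{s,\ \min_{J\subseteq D,\ |J|\le2r}\Psi(S,J)\Big\}.$$
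By (4), $\Psi(S,J)\ge b|J|$ in this range. So $f_D$ is nonnegative, and it is clearly monotone. Moreover, if $f_D(S)<s$, then every minimizing $J$ has $|J|<r$.

We check submodularity for two sets $S,S'$. If either has value $s$, the inequality follows from monotonicity. Otherwise, take minimizers $J,J'$. Then $|J\cup J'|\le2r$, and
$$\Psi(S\cup S',J\cup J')+\Psi(S\cap S',J\cap J')\le\Psi(S,J)+\Psi(S',J'),$$
because $(S\cap S')\cup A(J\cap J')\subseteq(S\cup A(J))\cap(S'\cup A(J'))$.

Write $f_0=f_{[M]}$ and $f_i=f_{[M]\setminus\{i\}}$. For $j\ne i$, the choice $J=\{j\}$ gives $f_i(A_j)\le2b$. Applying (4) to $J\cup\{i\}$ gives $f_i(A_i)\ge s-b$.

**Indistinguishability.** We have $f_0\le f_i\le s$. If $f_0(S)=s$, all these functions agree on $S$. Otherwise, fix a minimizer $J$ for $f_0(S)$; then $f_i(S)=f_0(S)$ for all $i\notin J$. So each query distinguishes fewer than $r$ of the functions $f_i$ from $f_0$.

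Fix the random choices of the algorithm and run it on $f_0$. Mark every index distinguished by a query. Also mark one index $j$ such that $A_j$ contains the output. For an unmarked $i$, the run on $f_i$ is identical, and its output has value at most $2b$.

At most $Qr+1$ indices are marked. For uniformly random $i$, the expected value of the output is thus at most
$$2b+\frac{s(Qr+1)}M\le2b+1.$$
Averaging over the random choices, we find an $i$ for which the ratio is at most $(2b+1)/(s-b)\le6/r$. ∎

## C Approximation by Coverage Functions: Proof of Theorem 3.2

For each integer power of two $\tau$, let $W_\tau=\{x:\tau/n\le f(\{x\})\le\tau\}$. We construct a coverage function $g_\tau$ for each of the finitely many nonempty sets $W_\tau$. For the others, we set $g_\tau=0$.

**One scale.** Write $W=W_\tau$. Let $\mathcal L$ be the family of nonempty subsets of $W$ of value at most $\tau$. Let $q$ maximize $\sum_{x\in W}\ln q_x$ over the convex hull of the vectors $(\tau/f(A))\mathbf 1_A$, for $A\in\mathcal L$. All singletons of $W$ lie in $\mathcal L$, so $q$ is positive on $W$. Define
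$$\ell(B)=\frac\tau n\sum_{x\in B\cap W}\frac1{q_x}.$$
First-order optimality gives $(\tau/f(A))\sum_{x\in A}1/q_x\le|W|\le n$ for $A\in\mathcal L$. Hence $\ell(A)\le f(A)$ on $\mathcal L$, and so for all $B$,
$$\min\{\tau,\ell(B)\}\le f(B\cap W).\tag{5}$$

Write $q=\sum_{A\in\mathcal L}\lambda_A\mathbf 1_A$, where $\lambda\ge0$ and $\sum_A\lambda_Af(A)=\tau$. Then $\Lambda=\sum_A\lambda_A\ge1$. The distribution $\mu=\lambda/\Lambda$ has mean value $a=\tau/\Lambda$, and it satisfies $L(B\cap W)=\Lambda n\,\ell(B)/\tau$.

Apply Lemma 3.3 with $r=\lceil t\Lambda\rceil$, so that $ra\le2t\tau$ and $\Lambda n/r\le t^2$. Since $c_w(B)=c_w(B\cap W)$, that lemma and Lemma 2.5 give
$$r\,c_w(B)\le f(B\cap W)\le2t\tau+t\sqrt{\ell(B)\cdot r\,c_w(B)}.\tag{6}$$
Set
$$g_\tau(B)=\tau\big(1-e^{-\ell(B)/\tau}\big)+r\,c_w(B).$$
Consider a random set that contains each $x$ independently with probability $1-e^{-\ell(\{x\})/\tau}$. The first term of $g_\tau(B)$ is $\tau$ times the probability that this set meets $B$. So $g_\tau$ is a coverage function. By (5) and (6), $g_\tau(B)\le2f(B\cap W_\tau)$.

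**Combining the scales.** Let
$$\tilde g(B)=\max_{x\in B}f(\{x\})+\sum_\tau g_\tau(B).$$
The value $f(B\cap W_\tau)$ is at most $\min\{f(B),n\tau\}$, and it is zero when $\tau>nf(B)$. Its sum over $\tau$ is therefore at most $(2\log_2n+3)f(B)$. It follows that $\tilde g\le(4\log_2n+7)f$.

Conversely, if $\tilde g(B)=0$, then $f(B)=0$ by subadditivity. Otherwise, choose the power of two $\tau$ with $2\tilde g(B)<\tau\le4\tilde g(B)$. No element of $B$ has value above $\tau$, so $f(B\setminus W_\tau)\le\tau$.

If $W_\tau$ is nonempty, then $g_\tau(B)<\tau/2$ forces $\ell(B)<\tau$ and $r\,c_w(B)<\tau$. By (6), $f(B\cap W_\tau)\le3t\tau$. This bound also holds if $W_\tau$ is empty. Thus $f(B)\le4t\tau\le16t\,\tilde g(B)$.

The coverage function $g=\tilde g/(4\log_2n+7)$ therefore satisfies
$$g\le f\le16t\,(4\log_2n+7)\,g.\qquad∎$$
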